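\documentclass{article}
\usepackage[margin=1.5in]{geometry}
\usepackage{indentfirst}
\usepackage{cite,amsmath,amssymb,amsfonts,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Erasure Patterns of Maximally Recoverable\\ Tensor Codes Are Universal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tensor codes protect an array by placing $a$ parity checks on every column and $b$ parity checks on every row.
Describing the erasure patterns that they can correct is a basic problem in distributed storage, and the same problem appears in rigidity theory and in low rank matrix completion.
For $a=1$, the answer is a counting condition that holds in every characteristic and is attained by Reed--Solomon codes, as a consequence of the GM--MDS theorem.
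In this paper, we show that for all $a\geq2$ and $b\geq3$, every arithmetic formula can be written as an erasure pattern that is correctable exactly when the formula is a nonzero polynomial.
When $b$ is part of the input, recognizing correctable patterns is polynomial time equivalent to symbolic determinant identity testing. So is recognizing independent graphs for generic rigidity in $\mathbb R^d$, with $d$ part of the input.
Furthermore, for all $a\geq2$ and $b\geq3$, the correctable patterns depend on the characteristic, large products of Reed--Solomon codes are never maximally recoverable, and the optimal field size for an $n\times n$ array is $n^{\Theta(n)}$.
The generic tensor product is also not the freest product of two uniform matroids, which answers a question of Mason and disproves a conjecture of Jackson and Tanigawa.
\end{abstract}

\section{Introduction}
A standard way of protecting an $m\times n$ array against erasures is to require its columns to lie in a code of redundancy $a$ and its rows to lie in a code of redundancy $b$.
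The resulting tensor code is called maximally recoverable (MR) if it corrects every erasure pattern that some code with the same parameters and characteristic corrects.
Gopalan \textit{et al.} \cite{gopalan2017} asked which patterns these are, and answered the question for $a=1$ by a counting condition.
Brakensiek \textit{et al.} \cite{bgm2022,bgm2023} related this case to higher order MDS codes and gave a polynomial time test for it. They also showed that generic Reed--Solomon codes are MR for $a=1$, using the GM--MDS theorem on support constrained generator matrices \cite{dau2014,lovett2018,yildiz2018}.

Much less is known when $a,b\geq2$; see \cite{survey2026} for a recent survey.
Holzbaur \textit{et al.} \cite{holzbaur2021} showed that the natural counting condition is no longer sufficient.
It was shown in \cite{bdggz2024} that the correctable patterns in characteristic zero are the independent sets of bipartite rigidity \cite{kalai2016}, and, for $a=b$, of low rank matrix completion \cite{singer2010}.
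They are described combinatorially for $a=b=2$ by Bernstein \cite{bernstein2017} and for $m-a\leq3$ in \cite{bdggz2024}, and in these cases they do not depend on the characteristic \cite{bdggz2024}.
For general parameters, Mason \cite{mason1981} asked whether the generic tensor product is the freest product of two uniform matroids, and Jackson and Tanigawa \cite{jackson2024} conjectured a stronger statement in dual form.
Assuming a positive answer, Brakensiek \textit{et al.} \cite{bcdz2025} obtained a deterministic polynomial time test for correctability.
It has also been asked whether Reed--Solomon codes remain as good as generic codes beyond the GM--MDS setting; see \cite{bdg2024gm} and, in the language of rigidity, \cite{crespo2023}.

In this paper, we will show that the picture changes completely once $a\geq2$ and $b\geq3$.
Every ruler construction on the columns of the parity check matrix of the row code can be written as an erasure pattern, and hence so can every arithmetic formula.
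As a result, an efficient deterministic test for correctability would derandomize identity testing, even for $(a,b)=(2,3)$ (Theorem \ref{thm:complexity}). Corresponding statements follow for matrix completion and for rigidity (Corollary \ref{cor:rigidity}).
The same construction shows that the characteristic matters (Theorem \ref{thm:char}) and that Reed--Solomon and Gabidulin codes fail to be MR (Theorem \ref{thm:rs}). It determines the field size of MR codes (Theorem \ref{thm:field}), for which the lower bounds of \cite{bgm2022,bdg2024field} are polynomial when $a$ and $b$ are fixed. Finally, it answers Mason's question in the negative (Theorem \ref{thm:mason}).
To our knowledge, each of these statements is new.

Our construction shares two devices with the treatment of support constraints by Yildiz and Hassibi \cite{yildiz2019}.
The first is that $k-1$ prescribed zeros single out one codeword of a $k$-dimensional MDS code up to scaling, so that a zero pattern can serve as the name of a vector.
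The second is that a tight family of constraints can be replaced by the single block that it spans.
In \cite{yildiz2019}, these are used to break a given pattern into smaller ones. We use them in the opposite direction, to assemble patterns out of small blocks.
Testing one intersection of spans by an erasure pattern goes back to \cite{bgm2022}; the new point is that a second column parity allows spans and intersections to be nested to any depth.
The passage from ruler constructions to arithmetic is classical and is due to von Staudt and von Neumann \cite{vonneumann1960} (see also \cite{sturmfels1991}). A different connection between matroid tensor products and division rings is studied in \cite{berczi2025}.

The paper is arranged as follows.
Section \ref{sec:coding} defines the patterns, works out two small examples, and derives the results on codes from two claims (Claims \ref{claim:ruler} and \ref{claim:formula}).
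Section \ref{sec:algebraic} proves both claims in a more general form, over division rings, which is what Mason's question requires.
Section \ref{sec:conclusion} lists the cases that remain open.

\section{Tensor Codes with Support Constraints}
\label{sec:coding}
We begin with the definition of correctable patterns and three elementary properties.
Next, we attach a pattern to every ruler construction and to every matrix of formulas.
The theorems of this section are then read off from these patterns.

\subsection{Correctable Patterns}
Let $\mathbb F$ be a field, and let $m>a$ and $n>b$.
Let $\mathbf P\in\mathbb F^{a\times m}$ and $\mathbf H\in\mathbb F^{b\times n}$ have full row rank, with columns $g_1,\dots,g_m$ and $h_1,\dots,h_n$.
The column code is $\mathcal A=\ker\mathbf P$ and the row code is $\mathcal B=\ker\mathbf H$.
The tensor code $\mathcal A\otimes\mathcal B$ consists of the $m\times n$ arrays $(c_{ij})$ such that
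\begin{equation}
\label{eq:checks}
    \sum_{i=1}^m g_ic_{ij}=0\quad\forall j\in[n],\qquad
    \sum_{j=1}^n h_jc_{ij}=0\quad\forall i\in[m].
\end{equation}
Recall that $\mathcal A$ is MDS if any $a$ of the $g_i$ are linearly independent, and similarly for $\mathcal B$.

The code \emph{corrects} a pattern $\mathcal E\subset[m]\times[n]$ if its only codeword supported in $\mathcal E$ is zero.
This property is unaffected by row operations on $\mathbf H$ and by scaling its columns, and likewise for $\mathbf P$.
For $p$ a prime or zero, $\mathcal E$ is \emph{correctable in characteristic $p$} if some tensor code with parameters $(m,n,a,b)$ over a field of characteristic $p$ corrects it.
A code is MR if it corrects all patterns that are correctable in its own characteristic.

The following properties are standard, and short proofs are included in Appendix \ref{appx:properties}.
\begin{enumerate}[label=\textbf{P\arabic*.},ref=P\arabic*]
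    \item \label{p:generic}
    A pattern is correctable in characteristic $p$ if and only if it is corrected by the \emph{generic} code, in which the entries of $\mathbf P$ and $\mathbf H$ are independent indeterminates over the prime field. Both factors of the generic code are MDS.
    \item \label{p:mds}
    Both factors of an MR code are MDS.
    \item \label{p:padding}
    Let $\mathcal E^+$ be obtained from $\mathcal E$ by appending a fully erased row. Let $\mathcal A^+$ be an MDS code of redundancy $a+1$, and let $\mathcal A$ be its puncturing at the new row. Then $\mathcal A^+\otimes\mathcal B$ corrects $\mathcal E^+$ if and only if $\mathcal A\otimes\mathcal B$ corrects $\mathcal E$. Moreover, $\mathcal E^+$ is correctable for $(a+1,b)$ if and only if $\mathcal E$ is correctable for $(a,b)$. The same holds for columns.
\end{enumerate}

\subsection{Ruler Expressions}
Fix $n_0\leq n$. We define sums and terms recursively.
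A \emph{term} is either an index $j\in[n_0]$ or a \emph{meet} $S'\wedge S''$ of two sums.
A \emph{sum} is a nonempty list $T_1\vee\dots\vee T_\ell$ of terms, in which no index is listed twice.
Each of them has a value, which is a subspace of $\mathbb F^b$:
\begin{equation}
\begin{gathered}
    V(j)=\operatorname{span}\{h_j\},\qquad V(S'\wedge S'')=V(S')\cap V(S''),\\
    V(T_1\vee\dots\vee T_\ell)=V(T_1)+\dots+V(T_\ell).
\end{gathered}
\end{equation}
A sum is \emph{direct} if the values of its terms are independent subspaces.

A \emph{ruler expression} is a sum, viewed as a rooted tree. Thus, repeated subexpressions count as different nodes, and an expression with $t$ meets has $2t+1$ sums.
We call the expression \emph{proper} for $\mathbf H$ if all of these sums are direct.

Suppose that $m\geq2t+3$ and $n\geq n_0+bt$.
Set aside two \emph{reference rows} and one row for each sum. Besides the columns $1,\dots,n_0$, set aside a block $J_T$ of $b$ further columns for each meet $T$.
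The \emph{pattern of the expression} consists of the following cells:
\begin{enumerate}[label=(\alph*)]
    \item In column $j\in[n_0]$, the two reference rows and the rows of all sums that list $j$ as a term.
    \item In every column of $J_T$, where $T=S'\wedge S''$ is a term of the sum $S$, the three rows $S$, $S'$ and $S''$.
\end{enumerate}

\begin{claim}
\label{claim:ruler}
Let $a=2$, and let $\mathcal A$ and $\mathcal B$ be MDS. Then $\mathcal A\otimes\mathcal B$ corrects the pattern of a ruler expression if and only if the expression is proper for $\mathbf H$.\hfill$\diamond$
\end{claim}
The proof is postponed to Section \ref{sec:algebraic}.

\subsection{Examples}
\label{sec:examples}
Let $a=2$ and $b=3$, so that the $h_j$ are points of a projective plane. Consider the expression in Pascal's theorem,
\begin{equation}
\label{eq:pascal}
    \big((1\vee2)\wedge(4\vee5)\big)\vee\big((2\vee3)\wedge(5\vee6)\big)\vee\big((3\vee4)\wedge(6\vee1)\big).
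\end{equation}
Its pattern is the following $9\times15$ array, where $\times$ marks an erasure. The first two rows are the reference rows and the third one is the root.
\begin{equation*}
\left(\begin{array}{cccccc|ccc|ccc|ccc}
\times&\times&\times&\times&\times&\times&0&0&0&0&0&0&0&0&0\\
\times&\times&\times&\times&\times&\times&0&0&0&0&0&0&0&0&0\\\hline
0&0&0&0&0&0&\times&\times&\times&\times&\times&\times&\times&\times&\times\\
\times&\times&0&0&0&0&\times&\times&\times&0&0&0&0&0&0\\
0&0&0&\times&\times&0&\times&\times&\times&0&0&0&0&0&0\\
0&\times&\times&0&0&0&0&0&0&\times&\times&\times&0&0&0\\
0&0&0&0&\times&\times&0&0&0&\times&\times&\times&0&0&0\\
0&0&\times&\times&0&0&0&0&0&0&0&0&\times&\times&\times\\
\times&0&0&0&0&\times&0&0&0&0&0&0&\times&\times&\times
\end{array}\right)
\end{equation*}
If $\mathcal B$ is MDS, the six inner sums are direct, and only the root has to be checked.
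Choose coordinates in which $h_1,h_3,h_5$ are the unit vectors, and write $h_2=\alpha$, $h_4=\beta$, $h_6=\gamma$. All coordinates of $\alpha,\beta,\gamma$ are nonzero, and the three meets are spanned by
\begin{equation*}
    (\beta_1/\beta_2,\,1,\,\alpha_3/\alpha_2),\qquad
    (1,\,\gamma_2/\gamma_1,\,\alpha_3/\alpha_1),\qquad
    (\beta_1/\beta_3,\,\gamma_2/\gamma_3,\,1).
\end{equation*}
Divide the three coordinates by $\beta_1$, $\gamma_2$ and $\alpha_3$, respectively. We find that the pattern is corrected if and only if
\begin{equation}
\label{eq:conic}
    \det\begin{pmatrix}
    1/\alpha_1&1/\alpha_2&1/\alpha_3\\
    1/\beta_1&1/\beta_2&1/\beta_3\\
    1/\gamma_1&1/\gamma_2&1/\gamma_3
    \end{pmatrix}\neq0.
\end{equation}
This holds for indeterminate entries, so the pattern is correctable in every characteristic.
On the other hand, suppose that a nonzero quadratic form vanishes at $h_1,\dots,h_6$. Since it vanishes at the unit vectors, it equals $\mu_1x_2x_3+\mu_2x_1x_3+\mu_3x_1x_2$. Then $(\mu_1,\mu_2,\mu_3)$ lies in the kernel of the matrix in (\ref{eq:conic}), and the pattern is not corrected.

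As a second example, take the diagonal points of a quadrangle,
\begin{equation}
\label{eq:fano}
    \big((1\vee2)\wedge(3\vee4)\big)\vee\big((1\vee3)\wedge(2\vee4)\big)\vee\big((1\vee4)\wedge(2\vee3)\big),
\end{equation}
whose pattern has size $9\times13$. We may assume that $h_1,h_2,h_3$ are the unit vectors and $h_4=(1,1,1)$. The meets are spanned by $(1,1,0)$, $(1,0,1)$ and $(0,1,1)$, whose determinant is $-2$. Therefore, this pattern is correctable in every characteristic except $2$.

\subsection{Formulas as Erasure Patterns}
A \emph{formula} is a binary tree whose inner nodes are labeled by addition or multiplication and whose leaves are labeled by variables or by $\pm1$. Its size is the number of leaves. By Horner's rule, an integer with $\ell$ bits has a formula of size $O(\ell)$.

Let $b=\nu+1\geq3$, and let $e_0,\dots,e_\nu$ be the unit vectors of $\mathbb F^b$. Suppose that $\mathcal B$ is MDS and $n\geq b+1+r$. By row operations and column scalings, we can bring $\mathbf H$ to the form
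\begin{equation}
\label{eq:normal}
\begin{gathered}
    h_{\ell+1}=e_\ell\quad(0\leq\ell\leq\nu),\qquad h_{b+1}=e_0+\dots+e_\nu,\\
    h_{b+1+k}=e_0-\sum_{\ell=1}^\nu e_\ell\,y_{k\ell}\quad(k\in[r]).
\end{gathered}
\end{equation}
We call $y=(y_{k\ell})$ the \emph{coordinates} of $\mathcal B$. By Cramer's rule, each $y_{k\ell}$ is, up to sign, a ratio of products of maximal minors of the first $b+1+r$ columns of the original $\mathbf H$.

\begin{claim}
\label{claim:formula}
There is an absolute constant $\kappa$ with the following property.
Let $a\geq2$ and $b=\nu+1\geq3$. Let $\mathbf L$ be a $\nu\times\nu$ matrix of formulas of total size $s$ in the variables $Y_{k\ell}$, where $k\in[r]$ and $\ell\in[\nu]$.
For any $m\geq a+\kappa s$ and $n\geq r+\kappa bs$, one can compute in polynomial time a pattern $\mathcal E_{\mathbf L}\subset[m]\times[n]$ such that, over every field and for all MDS codes $\mathcal A$ and $\mathcal B$,
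\begin{equation}
    \mathcal A\otimes\mathcal B\text{ corrects }\mathcal E_{\mathbf L}\iff \mathbf L(y)\text{ is invertible},
\end{equation}
where $y$ denotes the coordinates of $\mathcal B$.\hfill$\diamond$
\end{claim}
This claim is also proved in Section \ref{sec:algebraic}.
For a single formula $f$, we write $\mathcal E_f$ for the pattern of $\mathbf L=\operatorname{diag}(f,1,\dots,1)$, with each zero entry written as $1+(-1)$.

Filling the unspecified entries in (\ref{eq:normal}) with indeterminates gives an MDS code whose coordinates are algebraically independent. Together with \ref{p:generic}, this yields
\begin{equation}
\label{eq:universal}
    \mathcal E_{\mathbf L}\text{ is correctable in characteristic }p
    \iff \det\mathbf L\neq0\text{ in characteristic }p,
\end{equation}
where $\det\mathbf L$ is regarded as a polynomial in the $Y_{k\ell}$.

\subsection{Complexity of Correctability}
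Fix a characteristic $p$. \emph{Formula identity testing} asks whether a given formula is a nonzero polynomial in characteristic $p$.
\emph{Symbolic determinant identity testing} (SDIT) asks the same for the determinant of a given matrix of affine linear forms with integer coefficients.
Both have efficient randomized algorithms, and derandomizing them is a central problem of complexity theory, closely tied to circuit lower bounds \cite{kabanets2004}.
All reductions in the next two statements are deterministic polynomial time many-one reductions.

\begin{theorem}
\label{thm:complexity}
Fix a characteristic $p$.
\begin{enumerate}[label=(\roman*)]
    \item For every fixed $a\geq2$ and $b\geq3$, formula identity testing reduces to deciding whether a pattern is correctable.
    \item When $a$ and $b$ are part of the input, deciding whether a pattern is correctable is equivalent to SDIT. This remains true under the restriction $a=2$, and under the restriction $a=b$.\hfill$\diamond$
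\end{enumerate}
\end{theorem}
\begin{proof}
Rename the $k$th variable of the input as $Y_{k1}$. Then (\ref{eq:universal}) gives (i), and it also gives the reduction from SDIT in (ii), where we may assume $\nu\geq2$.

Conversely, restrict (\ref{eq:checks}) for the generic code to arrays supported in $\mathcal E$. This is a linear system whose coefficients are variables or zeros. By \ref{p:generic}, $\mathcal E$ is correctable if and only if its matrix has full column rank.
If the matrix has more columns than rows, the answer is no. Otherwise, append columns of new variables until it is square, and test its determinant.
\end{proof}

A set of positions is \emph{independent for rank $d$ completion} if the corresponding entries of a generic complex matrix of rank $d$ are algebraically independent.
A graph is \emph{independent in $\mathbb R^d$} if, for generic positions $x_u\in\mathbb R^d$ of its vertices, the only edge weights $\omega_{uv}=\omega_{vu}$ with
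\begin{equation}
\label{eq:stress}
    \sum_{v:\,uv\text{ is an edge}}\omega_{uv}(x_u-x_v)=0\qquad\text{for every vertex }u
\end{equation}
are zero. These graphs are the independent sets of the generic rigidity matroid.

\begin{corollary}
\label{cor:rigidity}
Let $p=0$.
\begin{enumerate}[label=(\roman*)]
    \item For every fixed $d\geq3$, formula identity testing reduces to deciding independence for rank $d$ completion. With $d$ part of the input, the latter problem is equivalent to SDIT.
    \item Deciding whether a graph is independent in $\mathbb R^d$, with $d$ part of the input and given in unary, is equivalent to SDIT, even for bipartite graphs.\hfill$\diamond$
\end{enumerate}
\end{corollary}
The translations from tensor codes to these two problems are known \cite{bdggz2024,bolker1980}, and we give the details in Appendix \ref{appx:rigidity}.

\subsection{Characteristic, Algebraic Codes and Field Size}
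Throughout this subsection, $a\geq2$ and $b\geq3$ are fixed.

\begin{theorem}
\label{thm:char}
For every integer $N\geq1$ and all sufficiently large $m$ and $n$, some pattern is correctable in characteristic $p$ if and only if $p$ does not divide $N$. For $N=2$, it suffices that $m\geq a+7$ and $n\geq b+10$.\hfill$\diamond$
\end{theorem}
\begin{proof}
Apply (\ref{eq:universal}) to a formula for the constant $N$. For $N=2$, take the pattern of (\ref{eq:fano}) and append $a-2$ erased rows and $b-3$ erased columns, using \ref{p:padding}.
\end{proof}

Recall that a Gabidulin code with base field $\mathbb F_q$ is MDS and has a parity check matrix with columns $h_j=(\theta_j,\theta_j^q,\dots,\theta_j^{q^{b-1}})$ \cite{gabidulin1985}.
Over sufficiently large fields, Reed--Solomon and Gabidulin codes can meet every support constraint on the generator matrix that an MDS code can meet \cite{lovett2018,yildiz2018,yildiz2019}. The next theorem shows that this does not carry over to tensor codes, over any field.

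\begin{theorem}
\label{thm:rs}
The code $\mathcal A\otimes\mathcal B$ is not MR in either of the following cases:
\begin{enumerate}[label=(\roman*)]
    \item $\mathcal B$ is a generalized Reed--Solomon code, $m\geq a+7$ and $n\geq b+12$.
    \item $\mathcal B$ is a Gabidulin code with base field $\mathbb F_q$, and $m$ and $n$ are sufficiently large in terms of $q$, $a$ and $b$.\hfill$\diamond$
\end{enumerate}
\end{theorem}
\begin{proof}
By \ref{p:mds}, we may assume that $\mathcal A$ is MDS.

For (i), append $a-2$ erased rows and $b-3$ erased columns to the pattern of (\ref{eq:pascal}). The result is correctable, by \ref{p:padding} and Section \ref{sec:examples}.
Puncturing $\mathcal B$ at the appended columns leaves a generalized Reed--Solomon code of redundancy $3$. Its parity check columns are multiples of vectors $(1,\theta_j,\theta_j^2)$, so the form $x_1x_3-x_2^2$ vanishes on them. Hence, by Section \ref{sec:examples} and \ref{p:padding}, the pattern is not corrected.

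For (ii), let $r=b+2$. The $r\nu\geq2b+4$ coordinates of $\mathcal B$ are fixed rational functions over $\mathbb F_p$ of the $2b+3$ quantities $\theta_1,\dots,\theta_{b+1+r}$, and their denominators are nonzero on every Gabidulin code.
Therefore, there is a nonzero polynomial $f$ over $\mathbb F_p$, depending only on $q$ and $b$, that vanishes at the coordinates of every such code.
Write $f$ as a formula. Then $\mathcal E_f$ is correctable by (\ref{eq:universal}), but it is not corrected by Claim \ref{claim:formula}.
\end{proof}

\begin{theorem}
\label{thm:field}
Every MR tensor code for an $n\times n$ array needs a field with at least $n^{\Omega(n)}$ elements. Conversely, such a code exists over every field with at least $n^{O(n)}$ elements. The implied constants depend only on $a$ and $b$.\hfill$\diamond$
\end{theorem}
\begin{proof}
For a permutation $\sigma$ of $[r]$, let $f_\sigma=\sum_{k=1}^rY_{k1}Y_{\sigma(k)2}$.
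If $\sigma\neq\tau$, then $f_\sigma-f_\tau$ is nonzero in every characteristic and has a formula of size $O(r)$. So, for some $r=\Omega(n)$, all the patterns $\mathcal E_{f_\sigma-f_\tau}$ fit in the array and are correctable.
By \ref{p:mds} and Claim \ref{claim:formula}, the coordinates $y$ of an MR code satisfy $f_\sigma(y)\neq f_\tau(y)$ for all $\sigma\neq\tau$. Thus, the field has at least $r!$ elements.

The converse is the usual counting argument. A correctable pattern has at most $(a+b)n$ cells, so there are $n^{O(n)}$ of them. Each one is corrected whenever a certain nonzero minor, of degree at most $(a+b)n$ in the entries of $\mathbf P$ and $\mathbf H$, does not vanish.
Multiply these minors together with one maximal minor of $\mathbf P$ and one of $\mathbf H$. The product has degree $n^{O(n)}$, so it takes a nonzero value over any field with more elements than its degree.
\end{proof}

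\begin{remark}
The range $a\geq2$, $b\geq3$ cannot be enlarged in Theorem \ref{thm:char} or in Theorem \ref{thm:rs}(i), apart from exchanging rows and columns.
For $a=1$ and for $a=b=2$, the characteristic plays no role \cite{bdggz2024}. Generic Reed--Solomon codes are MR for $a=1$ \cite{bgm2023}, and a generic code of redundancy $2$ is itself a generalized Reed--Solomon code.
\end{remark}

\section{Proofs of the Claims (and a Freer Matroid)}
\label{sec:algebraic}
We will prove both claims for row codes whose entries need not commute. This does not lengthen the proofs, and it produces matroids that do not come from any field.

\subsection{Problem Setup}
Let $\mathbb D$ be a division ring whose center contains $\mathbb F$. We regard $\mathbb D^b$ as a right vector space, so scalars are written on the right.
We keep $g_i\in\mathbb F^a$, but we now allow $h_j\in\mathbb D^b$. The tensor code is the right subspace of $\mathbb D^{m\times n}$ defined by (\ref{eq:checks}).
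The definitions of MDS codes, corrected patterns and proper expressions carry over without change, and so does the first statement of \ref{p:padding} for rows.

The normal form (\ref{eq:normal}) is also available. Indeed, $h_{b+1}$ is a combination of $h_1,\dots,h_b$ with nonzero coefficients. We absorb these coefficients into $h_1,\dots,h_b$, change the basis, and scale the next $r$ columns on the right. A formula is evaluated in $\mathbb D$ by multiplying in the order in which it is written.

\subsection{Main Result}
Claims \ref{claim:ruler} and \ref{claim:formula} are the special case $\mathbb D=\mathbb F$ of the following theorem.

\begin{theorem}
\label{thm:general}
Let $\mathcal A$ be an MDS code over $\mathbb F$ and let $\mathcal B$ be an MDS code over $\mathbb D$.
\begin{enumerate}[label=(\roman*)]
    \item If $a=2$, the tensor code corrects the pattern of a ruler expression if and only if the expression is proper for $\mathbf H$.
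    \item For $a,b,\mathbf L,m,n$ as in Claim \ref{claim:formula}, one can compute in polynomial time a pattern $\mathcal E_{\mathbf L}$, which does not depend on $\mathbb F$, $\mathbb D$ or the codes, such that the tensor code corrects $\mathcal E_{\mathbf L}$ if and only if $\mathbf L(y)$ is invertible over $\mathbb D$.\hfill$\diamond$
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:general}(i)}
We will first describe the arrays supported in the pattern that pass the column checks. Then, we will write the row checks as a system on the tree and solve it.\\

\textbf{Column checks:}
Let $T$ be a meet. Every column of $J_T$ has the same $m-3$ prescribed zeros, and $\mathcal A$ is MDS of dimension $m-2$.
Hence, these zeros determine a nonzero codeword $\lambda^T\in\mathbb F^m$ up to scaling, and its three remaining entries are nonzero.
The columns $j\in J_T$ must therefore be $\lambda^T\xi_j$, with arbitrary $\xi_j\in\mathbb D$. Define
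\begin{equation}
    w_T=\sum_{j\in J_T}h_j\xi_j\in\mathbb D^b.
\end{equation}
Since $\{h_j:j\in J_T\}$ is a basis of $\mathbb D^b$, choosing the $\xi_j$ is the same as choosing an arbitrary vector $w_T$.
As $\lambda^T$ has central entries, the block $J_T$ contributes $\lambda^T_iw_T$ to the check of row $i$.

In a column $j\in[n_0]$, the entries $c_{Sj}$ in the rows of the sums $S$ that list $j$ can be chosen freely. They determine the entries in the two reference rows, because any two of the $g_i$ form a basis of $\mathbb F^2$. All other columns are zero.\\

\textbf{Row checks:}
For a sum $S$ other than the root, let $\pi(S)$ be the meet of which $S$ is an operand. The check of row $S$ reads
\begin{equation}
\label{eq:kirchhoff}
    \sum_{\text{indices }j\text{ of }S}h_jc_{Sj}
    +\sum_{\text{meets }T\text{ of }S}\lambda^T_Sw_T
    =-\lambda^{\pi(S)}_Sw_{\pi(S)},
\end{equation}
where the left side runs over the terms of $S$, and the right side is zero for the root.

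Rows that contain no erasures pass their checks trivially, and the checks of the two reference rows are implied by the others. To see this, let $\sigma_i=\sum_jh_jc_{ij}$. For $\mu=1,2$, the column checks give
\begin{equation}
    \sum_i\mathbf P_{\mu i}\sigma_i=\sum_jh_j\sum_i\mathbf P_{\mu i}c_{ij}=0.
\end{equation}
If $\sigma_i=0$ outside the reference rows, then these two equations force the remaining two $\sigma_i$ to vanish, as the corresponding $g_i$ are independent.

Consequently, the codewords supported in the pattern are in linear bijection with the solutions $(c_{Sj},w_T)$ of the equations (\ref{eq:kirchhoff}).\\

\textbf{Proper $\implies$ corrected:}
In any solution, $w_T\in V(T)$ for every meet $T$. This follows by induction from the leaves: if $T=S'\wedge S''$, the left side of (\ref{eq:kirchhoff}) at $S'$ lies in $V(S')$, so $w_T\in V(S')$, and in the same way $w_T\in V(S'')$.

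Now suppose that the right side of (\ref{eq:kirchhoff}) at $S$ is zero, as it is at the root. Since $S$ is direct, every summand on the left is zero. Thus, $c_{Sj}=0$ and $w_T=0$ for all the terms of $S$.
The right sides at the operands of these meets are then zero as well. By induction from the root, the whole solution is zero.\\

\textbf{Corrected $\implies$ proper:}
Let $T=S'\wedge S''$ be a meet and let $w\in V(T)$. We claim that the unknowns below $T$ can be chosen so that, with $w_T=w$, the equations at all the sums below $T$ hold.
Indeed, $-\lambda^T_{S'}w\in V(S')$ is a sum of vectors, one from the value of each term of $S'$. Use these vectors as the summands on the left of (\ref{eq:kirchhoff}), which is possible since the coefficients $\lambda$ are nonzero. Do the same for $S''$, and continue by induction on the subtrees, which share no unknowns.

Suppose that some sum $S$ is not direct. Then there are vectors in the values of its terms that are not all zero and add up to zero.
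Use them as the summands on the left of (\ref{eq:kirchhoff}) at $S$, extend the assignment below the meets of $S$ as above, and set all other unknowns to zero.
The equations at $S$ and below it hold by construction, and the other equations involve only unknowns that were set to zero. This is a nonzero solution, so the pattern is not corrected.
\qed

\subsection{Proof of Theorem \ref{thm:general}(ii)}
By \ref{p:padding}, it suffices to treat $a=2$ and then append $a-2$ erased rows.
By part (i), it suffices to build an expression with $n_0=b+1+r$ and $O(s)$ meets that is proper exactly when $\mathbf L(y)$ is invertible.

Write $E_0,\dots,E_\nu$, $U$ and $H_1,\dots,H_r$ for the indices of the columns in (\ref{eq:normal}), in that order.
For distinct $i,j\in\{0,\dots,\nu\}$ and $x\in\mathbb D$, let $[x]_{ij}$ stand for a meet that has the value $(e_i-e_jx)\mathbb D$ and in which all sums are direct.
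Such meets are produced by the following rules, where $i,j,k$ are distinct in \ref{r:product} and \ref{r:sum}.

\begin{enumerate}[label=\textbf{R\arabic*.},ref=R\arabic*]
    \item \label{r:leaves}
    \emph{Constants and variables.} We can take
    \begin{align*}
        [-1]_{ij}&=(E_i\vee E_j)\wedge\Big(U\vee\bigvee_{l\neq i,j}E_l\Big),\\
        [y_{k\ell}]_{0\ell}&=(E_0\vee E_\ell)\wedge\Big(H_k\vee\bigvee_{l\neq0,\ell}E_l\Big).
    \end{align*}
    The values are read from (\ref{eq:normal}), and the sums are direct because $\mathcal B$ is MDS.

    \item \label{r:product}
    \emph{Products.} We can take
    $$[xz]_{ik}=\big([z]_{ij}\vee[x]_{jk}\big)\wedge(E_i\vee E_k).$$
    The first sum is direct, since only its first term has a nonzero $i$th coordinate. Its vectors with zero $j$th coordinate are the multiples of $(e_i-e_jz)+(e_j-e_kx)z=e_i-e_kxz$.

    \item \label{r:sum}
    \emph{Additions.} Let $W=\big([x]_{ij}\vee E_k\big)\wedge\big([z]_{ik}\vee E_j\big)$, whose value is $(e_i-e_jx-e_kz)\mathbb D$. We can take
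    $$[x+z]_{ij}=\big(W\vee[1]_{kj}\big)\wedge(E_i\vee E_j),$$
    because $(e_i-e_jx-e_kz)+(e_k-e_j)z=e_i-e_j(x+z)$. All the sums are direct for the same reason as in \ref{r:product}.
\end{enumerate}

Since $b\geq3$, a third index is always available. So, \ref{r:leaves} and \ref{r:product} give $[1]_{ij}=[(-1)(-1)]_{ij}$ for all $i\neq j$.
Multiplying by $1$ in \ref{r:product} changes either one of the two subscripts, and at most three such changes lead from any ordered pair to any other.
Hence, every constant $\pm1$ and every coordinate $y_{k\ell}$ is available with any subscripts, at the cost of $O(1)$ meets.

Rules \ref{r:product} and \ref{r:sum} use each operand exactly once. Therefore, by induction, a formula $f$ of size $s'$ gives $[f(y)]_{ij}$ for any $i\neq j$ with $O(s')$ meets. The expression itself depends only on $f$, $i$ and $j$.

Let $f_{\ell u}$ be the entries of $\mathbf L$, where $\ell,u\in[\nu]$. The sum
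\begin{equation}
    K_{\ell u}=[f_{\ell u}(y)]_{0\ell}\vee\bigvee_{l\neq0,\ell}E_l
\end{equation}
is direct, and its value is $\{v\in\mathbb D^b:v_\ell=-f_{\ell u}(y)v_0\}$.
Let $R_u=(\cdots(K_{1u}\wedge K_{2u})\wedge\cdots)\wedge K_{\nu u}$, where each intermediate meet is regarded as a sum with one term. Then
\begin{equation}
    V(R_u)=\Big(e_0-\sum_{\ell=1}^\nu e_\ell f_{\ell u}(y)\Big)\mathbb D.
\end{equation}
The required expression is $E_0\vee R_1\vee\dots\vee R_\nu$.
All of its sums other than the root are direct. The root is direct if and only if the columns of $\mathbf L(y)$ are linearly independent, that is, if and only if $\mathbf L(y)$ is invertible.

Since $s\geq\nu^2$, the number of meets is $t=O(s)$. The pattern needs $2t+3$ rows and $b+1+r+bt$ columns, which gives the stated bounds on $m$ and $n$.
\qed

\subsection{A Freer Matroid}
The patterns corrected by a linear code over a division ring are the independent sets of a matroid, namely that of the columns of its parity check matrix.
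For the generic tensor code, this matroid has rank $mn-(m-a)(n-b)$, and every $(a+1)\times(b+1)$ subarray is a circuit.
The conjecture of \cite{jackson2024} asserts that in characteristic zero it is the unique maximal matroid with these circuits. In other words, an independent set of any such matroid should be correctable.

\begin{theorem}
\label{thm:mason}
Let $a\geq2$ and $b\geq3$, and let $m$ and $n$ be sufficiently large. There is a matroid on $[m]\times[n]$ of rank $mn-(m-a)(n-b)$ in which every $(a+1)\times(b+1)$ subarray is a circuit, and which has an independent set that is not correctable in any characteristic.\hfill$\diamond$
\end{theorem}
\begin{proof}
Let $f=Y_{11}Y_{12}+(-1)Y_{12}Y_{11}$ and $r=1$. By (\ref{eq:universal}), $\mathcal E_f$ is not correctable in any characteristic.

Let $\mathbb F=\mathbb R$, let $\mathbb D$ be the quaternions, and let $\mathcal A$ be any real MDS code. In (\ref{eq:normal}), take $y_{11}=\mathbf i$, $y_{12}=\mathbf j$ and $y_{1\ell}=\ell$ for $\ell\geq3$.
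The span of any $b-1$ of $h_1,\dots,h_{b+1}$ is defined by an equation $v_l=0$ or $v_l=v_{l'}$. The entries of $h_{b+2}$ are nonzero and distinct, so any $b$ of the first $b+2$ columns are independent.
Choose the remaining columns one at a time, outside the span of any $b-1$ earlier ones. This is possible because $\mathbb D^b$ is not a finite union of proper real subspaces.
Then $\mathcal B$ is MDS and $f(y)=2\mathbf k\neq0$. By Theorem \ref{thm:general}(ii), $\mathcal E_f$ is independent in the matroid of $\mathcal A\otimes\mathcal B$.

A codeword is determined by any $m-a$ of its rows, and these can be arbitrary words of $\mathcal B$. So, the code has dimension $(m-a)(n-b)$, which gives the rank.
Finally, consider a codeword supported in $I\times J$, where $|I|=a+1$ and $|J|=b+1$. It has the form $c_{ij}=\lambda_i\xi_j$, where $\lambda\in\mathcal A$ is supported in $I$ and $\xi\in\mathcal B$ is supported in $J$. Nonzero choices of $\lambda$ and $\xi$ exist, and their supports are all of $I$ and $J$. Hence, $I\times J$ is a circuit.
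\end{proof}

\begin{remark}
The dual of this matroid is represented by the vectors $u_i\otimes v_j$, where $u_i$ and $v_j$ are the coordinate functionals of $\mathcal A$ and $\mathcal B$. Since the $u_i$ are real, it is a tensor product of the uniform matroids $U_{m-a,m}$ and $U_{n-b,n}$.
The complement of $\mathcal E_f$ spans this product, but it does not span the generic tensor product over any field. Thus, the generic product is not the freest one, and the hypothesis of the conditional algorithm in \cite{bcdz2025} fails.
\end{remark}

\section{Conclusion}
\label{sec:conclusion}
We have shown that two parity checks per column and three per row are enough for erasure patterns to express arbitrary polynomial identities.
The construction rests on one block, made of $b$ columns with the same three erasures, which carries an arbitrary vector to three rows at once and so computes an intersection.

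Theorem \ref{thm:complexity} does not rule out a deterministic polynomial time test for correctability. It shows that finding one for all parameters is the same problem as derandomizing SDIT.
Three questions are left open.
First, our patterns say nothing about $a=b=2$, since there are no nontrivial ruler constructions on a line.
Second, for fixed $a$ and $b$ we can encode formulas, but we do not know whether general determinants can be encoded as well.
Third, Corollary \ref{cor:rigidity}(ii) needs the dimension to grow with the graph, so it does not address rigidity in $\mathbb R^3$ or in any other fixed dimension.

\appendix
\section{Proofs of the properties of correctable patterns}
\label{appx:properties}
\begin{itemize}
    \item[\textbf{\ref{p:generic}.}]
    A code corrects $\mathcal E$ if and only if the system (\ref{eq:checks}), restricted to $\mathcal E$, has a nonzero minor of order $|\mathcal E|$. Such a minor is an integer polynomial in the entries of $\mathbf P$ and $\mathbf H$. If it is nonzero at some point in characteristic $p$, then it is nonzero at indeterminates. The maximal minors of a matrix of indeterminates are nonzero, so the generic factors are MDS.

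    \item[\textbf{\ref{p:mds}.}]
    Since $\mathcal B\neq0$, the pattern made of $a$ full rows is corrected if and only if $\mathcal A$ has no nonzero codeword supported in these rows. The generic code corrects all such patterns, so an MR code does too, and $\mathcal A$ is MDS. The argument for $\mathcal B$ is symmetric.

    \item[\textbf{\ref{p:padding}.}]
    Puncturing is a bijection from $\mathcal A^+$ to $\mathcal A$, and the deleted entry is a fixed $\mathbb F$-linear combination of the others. Hence, deleting the new row is a bijection from $\mathcal A^+\otimes\mathcal B$ to $\mathcal A\otimes\mathcal B$. It matches the codewords supported in $\mathcal E^+$ with those supported in $\mathcal E$, which proves the first statement.
    If $\mathcal E^+$ is correctable, apply this to the generic code. If $\mathcal A\otimes\mathcal B$ corrects $\mathcal E$, then $(\mathcal A\times\{0\})\otimes\mathcal B$ corrects $\mathcal E^+$.
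\end{itemize}

\section{Matrix Completion and Rigidity}
\label{appx:rigidity}
\begin{proof}[Proof of Corollary \ref{cor:rigidity}]
For (i), let $a=b=d$. A generic matrix of rank $d$ has the form $\mathbf P^{\mathsf T}\mathbf H$, and the tangent space at this point consists of the matrices $\mathbf P^{\mathsf T}\mathbf X+\mathbf Z\mathbf H$.
Its orthogonal complement is the generic tensor code. So, the tangent space projects onto the coordinates in $\mathcal E$ if and only if $\mathcal E$ is correctable.
By the Jacobian criterion, the former condition means that these entries are algebraically independent. Now apply Theorem \ref{thm:complexity}.

For (ii), the coefficients of (\ref{eq:stress}) are linear in the positions, so the problem reduces to SDIT as in the proof of Theorem \ref{thm:complexity}.
For the other direction, start from an $m\times n$ pattern with $a=b$. Append $k=m+n+5$ erased rows and $k$ erased columns, and let $d+1=b+k$.
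By \ref{p:padding}, this does not change correctability. View the new pattern as a bipartite graph on its rows and columns. The number of vertices is
\begin{equation}
\label{eq:few}
    m+n+2k\leq3k\leq\binom{k+1}{2}\leq\binom{d+2}{2}.
\end{equation}

Place the vertices generically, and let $g_i=(1,x_i)$ and $h_j=(1,x_j)$ be the homogeneous coordinates of the row and column vertices, written as column vectors. Up to scaling, these are the columns of generic matrices $\mathbf P$ and $\mathbf H$ with $d+1$ rows.
For edge weights $\omega_{ij}$, put $\rho_i=\sum_j\omega_{ij}$ and $\rho'_j=\sum_i\omega_{ij}$. Then (\ref{eq:stress}) becomes
\begin{equation}
\label{eq:homogeneous}
    \sum_j\omega_{ij}h_j=\rho_ig_i\quad\forall i,\qquad
    \sum_i\omega_{ij}g_i=\rho'_jh_j\quad\forall j.
\end{equation}
Following \cite{bolker1980}, we evaluate $\sum_{i,j}\omega_{ij}g_ih_j^{\mathsf T}$ in two ways and obtain
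\begin{equation}
    \sum_i\rho_i\,g_ig_i^{\mathsf T}=\sum_j\rho'_j\,h_jh_j^{\mathsf T}.
\end{equation}
The matrices $(1,x)(1,x)^{\mathsf T}$ span the space of symmetric matrices of order $d+1$, which has dimension $\binom{d+2}{2}$. By (\ref{eq:few}), they are linearly independent at our generic points. Hence, all $\rho_i$ and $\rho'_j$ vanish, and $\omega$ satisfies (\ref{eq:checks}).
Conversely, a solution of (\ref{eq:checks}) has $\rho_i=\rho'_j=0$ by its first coordinates, so it satisfies (\ref{eq:homogeneous}).
Therefore, the graph is independent in $\mathbb R^d$ if and only if the pattern is correctable, and Theorem \ref{thm:complexity}(ii) completes the proof.
\end{proof}

\end{document}
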